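\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Cc}{\mathcal C}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\Pp}{\mathcal P}
\newcommand{\e}{\epsilon}
\newcommand{\wcol}{\operatorname{wcol}}
\newcommand{\ccol}{\operatorname{ccol}}
\newcommand{\CR}{\operatorname{CReach}}

\title{Testing $H$-freeness on sparse graphs:\\ a characterization for monotone classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A tester for $H$-freeness looks at a few edges of a graph and must tell graphs with no subgraph $H$ from graphs that are far from having none. In the random neighbor model, constantly many queries are known to suffice for every $H$ on each class of bounded expansion. It was left open whether this extends to nowhere dense classes and, more generally, which classes have such testers for all $H$.

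We answer both questions for monotone (subgraph-closed) classes. Replace paths by cycles in the definition of the weak coloring numbers. We prove that a monotone class has constant-query one-sided testers for all $H$ if and only if the resulting numbers can be made bounded by deleting $\e n$ edges, for every $\e>0$. The answer stays the same when degree, neighbor and pair queries are allowed.

These classes lie strictly between bounded expansion and nowhere denseness. The latter is the threshold for another regime: $n^{o(1)}$ queries suffice on nowhere dense classes, while on every other monotone class some $H$ requires $\Omega(n^{1/4})$ queries.
\end{abstract}

\noindent\textbf{Keywords:} property testing, sparsity, coloring numbers, nowhere dense classes.

\section{Introduction}

If a huge graph is full of copies of a small pattern, can one of them be found by looking at a handful of edges? This is a basic question of \emph{property testing}. An $n$-vertex graph is \emph{$\e$-far} from being $H$-free if more than $\e n$ edges must be deleted to destroy all subgraphs isomorphic to $H$. A \emph{tester} accesses its input through an oracle, and has to accept $H$-free graphs and reject $\e$-far ones, each with probability at least $2/3$. It has \emph{one-sided error} if it never rejects an $H$-free graph.

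For every $H$, a number of queries independent of $n$ suffices in the dense model (where distance is scaled by $n^2$) and in the bounded degree model; see \cite{Gol17}. Sparse graphs with unbounded degrees are harder, since a tester sees almost nothing of the neighborhood of a vertex of large degree. Two oracles are common for these graphs. In the \emph{random neighbor model}, a query at a vertex returns one of its neighbors at random. The stronger \emph{general model} offers degree, $i$th neighbor and adjacency queries. In both, the answer to our question depends on the class that the input comes from. We call a class \emph{testable} if, for every $H$, it has one-sided testers for $H$-freeness with constant query complexity.

\medskip\noindent\textbf{State of the art.}
Czumaj and Sohler \cite{CS19} proved that proper minor-closed classes are testable in the random neighbor model. They used this to describe the properties that have one-sided testers on these classes, and Esperet and Norin \cite{EN22} showed that all monotone properties are among them. Testability was extended to all classes of bounded expansion by Humeau, Kant\'e, Mock, Picavet and Vigny \cite{HKMPV26}, and by Awofeso, Greaves, Lachish, Levi and Reidl \cite{AGLLR25b}. To our knowledge, this is the most general sufficient condition known.

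On the negative side, Eden, Levi and Ron \cite{ELR24} showed that $C_4$-freeness requires $\Omega(n^{1/4})$ queries on graphs of bounded degeneracy. Bounding the $r$-admissibility for a single $r$ does not make a class testable either \cite{AGLR25}. Lachish, Levi, Newman and Reidl \cite{LLNR26} fix the class to be that of all graphs of bounded degeneracy, and determine which finite families of forbidden subgraphs can be tested there.

The border itself has not been located. Awofeso et al.\ \cite{AGLLR25b} set the goal of characterizing the testable classes, which they call $H$-testable. Humeau et al.\ \cite{HKMPV26} ask how far beyond bounded expansion one can go, and single out nowhere dense classes.

\medskip\noindent\textbf{Our contribution.}
We characterize the testable classes among those closed under taking subgraphs, which are called \emph{monotone}. Given a linear order on the vertices of a graph, let each vertex $x$ record the smallest vertex of every edge, and of every cycle of length at most $k$, that contains $x$. The \emph{cyclic coloring number} $\ccol_k$ is the largest number of vertices recorded by one vertex, for the best order. With paths in place of cycles one gets the weak coloring numbers, which characterize bounded expansion. Our main result, Theorem~\ref{thm:main}, is the following.

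\begin{quote}
\emph{A monotone class is testable if and only if, for all $k$ and $\e>0$, there is an $m$ such that each graph $G$ of the class has $\ccol_k\le m$ after the deletion of at most $\e|V(G)|$ edges. This holds both in the random neighbor model and in the general model.}
\end{quote}

An equivalent condition is that the class has bounded degeneracy and that, for each $k$, every family of edge-disjoint $k$-cycles has a constant fraction forming vertex-disjoint \emph{bouquets}. A bouquet is a set of cycles with a common vertex. Thus the way short cycles overlap decides the matter for all graphs $H$ at once. The sufficiency of these conditions does not need monotonicity.

We then compare testability with the two main notions of sparsity. For monotone classes,
\[
\text{bounded expansion}\ \Longrightarrow\ \text{testable}\ \Longrightarrow\ \text{nowhere dense},
\]
and neither implication can be reversed. In particular, constant query complexity fails on some $2$-degenerate nowhere dense class, even for $C_4$ and with two-sided error. Each of the two notions nevertheless has an exact meaning for testing. A monotone class has bounded expansion if and only if it stays testable when vertices are duplicated (Corollary~\ref{cor:twins}). It is nowhere dense if and only if $n^{o(1)}$ queries suffice for every $H$ (Theorem~\ref{thm:nd}).

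\medskip\noindent\textbf{Organization and techniques.}
Section~\ref{sec:upper} analyzes the tester. Following \cite{CS19,HKMPV26}, we repeatedly refine a large family of edge-disjoint copies of $H$. Instead of reducing to bounded treedepth, we walk along a maximum-weight spanning tree of $H$ and show that the remaining edges close up by themselves. The query complexity is polynomial in $\ccol_k$ and $1/\e$.

Section~\ref{sec:lower} proves the converse. The lower bounds of \cite{ELR24,AGLR25,LLNR26} construct their own hard inputs, whereas we have to find hard inputs, and a suitable $H$, inside a class about which we know very little. Dependencies between the roles of high-degree vertices, and the cactus-like graphs that a tester sees, are central in \cite{LLNR26}. Our preorder $\preceq$ and our graphs $U(T)$ are close to these notions. The new steps are the extraction of a family with simple dependencies, by a sunflower argument in the spirit of F\"uredi \cite{Fur83}, and an extremal choice of $H$. Section~\ref{sec:sparsity} derives the consequences for bounded expansion and nowhere dense classes.

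\section{Preliminaries}

\subsection{Graph notations}

Graphs are finite and simple, and $|G|=|V(G)|$. A \emph{copy} of $H$ in $G$ is an injection $h\colon V(H)\to V(G)$ that maps edges to edges. We often identify a copy with its image, and we call the vertices of $H$ \emph{positions}. The positions of the cycle $C_k$ are the elements of $\mathbb Z_k$. For a family $\Hh$ of copies, $d_\Hh(x)$ is the number of members containing the vertex $x$.

As in \cite{HKMPV26}, a family is \emph{uniformly colored} if $h(u)=h'(u')$ implies $u=u'$ for all members $h,h'$. Each vertex on a member then has a well-defined position. A position $u$ \emph{determines} a position $v$ if any two members that agree at $u$ also agree at $v$. It is \emph{private} if it determines all positions, that is, if each vertex at position $u$ lies on a single member. These relations persist in subfamilies.

\begin{definition}
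A family of cycles is a \emph{bouquet forest} if each connected component of its union has a vertex lying on all the members in that component. A class has the \emph{bouquet property} if for every $k\ge3$ there is $c>0$ such that every family $\Qq$ of edge-disjoint $k$-cycles in a graph of the class contains a bouquet forest with at least $c|\Qq|$ members.
\end{definition}

\subsection{Sparsity}

A graph is \emph{$D$-degenerate} if its vertices can be ordered so that each has at most $D$ smaller neighbors. The \emph{$r$-subdivision} of a graph or multigraph puts $r$ new vertices on each edge; the old vertices are its \emph{branch vertices}.

Given a linear order on $V(G)$, a vertex $y$ is \emph{weakly $k$-reachable} from $x$ if it is the smallest vertex of some $x$--$y$ path of length at most $k$. The \emph{weak coloring number} $\wcol_k(G)$ \cite{KY03} is the minimum over all orders of the largest number of vertices weakly $k$-reachable from one vertex. We use the following facts; see also \cite{NO12}.

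\begin{enumerate}
\item[(S1)] A class has bounded expansion if and only if $\wcol_k$ is bounded on it for every $k$ \cite{Zhu09}. Graphs of treewidth at most $t$ have $\wcol_k\le\binom{k+t}{t}$ \cite{GKRSS18}.
\item[(S2)] A monotone class $\Cc$ has bounded expansion if and only if, for every $r$, the graphs that have a subdivision in $\Cc$ with at most $r$ new vertices per edge have bounded average degree \cite{Dvo07}.
\item[(S3)] A monotone class is nowhere dense if and only if there is no $r\ge1$ for which it contains the $r$-subdivision of every graph \cite{NO11}.
\item[(S4)] On a nowhere dense class, $\wcol_k(G)=O(|G|^\delta)$ for all fixed $k$ and $\delta>0$ \cite{NO11}.
\end{enumerate}

\begin{definition}
Given a linear order on $V(G)$, let $\CR_k[x]$ consist of $x$ and of the smallest vertex of each edge, and of each cycle of length at most $k$, containing $x$. The \emph{cyclic coloring number} $\ccol_k(G)$ is the minimum of $\max_x|\CR_k[x]|$ over all orders.

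A class $\Cc$ is \emph{cyclically sparse} if for all $k\ge1$ and $\e>0$ there is $m$ such that every $G\in\Cc$ has a set $F$ of at most $\e|G|$ edges with $\ccol_k(G-F)\le m$.
\end{definition}

Clearly $\ccol_k(G)\le\wcol_k(G)$, so classes of bounded expansion are cyclically sparse. Also, a graph with $\ccol_k\le m$ is $(m-1)$-degenerate.

\subsection{Property testing and complexity}

A tester for $H$-freeness on $\Cc$ may depend on $H$, $\e$, $\Cc$ and $n$. Its input is an $n$-vertex graph of $\Cc$, given by a \emph{representation}: an assignment of the names $1,\dots,n$ to the vertices, and an order on each adjacency list. It must be correct for every representation.

In the \emph{random neighbor model}, a query names a vertex and receives an independent uniformly random neighbor, or an error if there is none. In the \emph{general model}, a query asks for the degree of a vertex, for the $i$th entry of its list, or whether two vertices are adjacent. Two general queries simulate a random neighbor query.

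A class is \emph{testable} in a model if, for all $H$ and $\e>0$, there is a one-sided tester whose number of queries is bounded independently of $n$. If $H$ has no edges, then $n$ alone decides $H$-freeness, so we assume that $H$ has an edge. We also assume $\e\le1$.

\subsection{Random exploration and the tester}

We use a version of the random search of \cite{CS19}. Let $k=|H|$, and let $B_k$ be the complete $k$-ary rooted tree of depth $k$. An \emph{exploration} maps the root of $B_k$ to a uniformly random vertex of $G$, and stops if this vertex is isolated. Otherwise it maps each further node to a random neighbor of the image of its parent. This takes at most $2k^k$ queries.

The algorithm $\texttt{Tester}(H,N)$ runs $N$ independent explorations. It rejects if the graph on $V(G)$ formed by the returned edges contains $H$, and accepts otherwise. It never rejects an $H$-free graph.

\section{Testing $H$-freeness on cyclically sparse classes}\label{sec:upper}

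The classes in this section need not be monotone.

\subsection{Reduction to families that random queries can follow}

The next two lemmas are variants of lemmas in \cite{CS19,HKMPV26}.

\begin{lemma}\label{lem:color}
Every family $\Hh$ of copies of a $k$-vertex graph $H$ has a uniformly colored subfamily with at least $k^{-k}|\Hh|$ members.
\end{lemma}
\begin{proof}
Give each vertex of $G$ an independent uniform color from $V(H)$. Keep $h$ if $h(u)$ has color $u$ for all $u$. Each member is kept with probability $k^{-k}$.
\end{proof}

Let $uv\in E(H)$, and let $x$ be a vertex at position $u$ in a uniformly colored family. A query at $x$ \emph{succeeds for $v$} if it returns $h(v)$ for some member $h$ containing $x$.

\begin{lemma}\label{lem:clean}
Let $G$ have $n$ vertices and at most $Dn$ edges, and let $\Hh$ be a uniformly colored family of at least $\alpha n$ edge-disjoint copies of $H$. Put $\gamma=\alpha/(4D)$. There is a subfamily with at least $\alpha n/2$ members in which, for every $uv\in E(H)$, a query at any vertex at position $u$ succeeds for $v$ with probability at least $\gamma$.
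\end{lemma}
\begin{proof}
As long as some vertex $x$ lies on at least one and fewer than $\gamma\deg(x)$ remaining members, delete these members. Each vertex is treated at most once, so at most $2\gamma Dn=\alpha n/2$ members are lost. By edge-disjointness, the remaining members $h$ through a vertex $x$ at position $u$ give at least $\gamma\deg(x)$ distinct neighbors $h(v)$.
\end{proof}

\subsection{Reduction to families in which every cycle has a root}

\begin{lemma}\label{lem:rooted}
Let $H$ have $k$ vertices and $p$ edges. Let $G$ be an $n$-vertex graph that is $\e$-far from being $H$-free, with $\ccol_k(G-F)\le m$ for some set $F$ of at most $\e n/2$ edges. Put $\alpha=\e/(2pk^kk!\,m^{k^2})$.

There are an order on $V(H)$ and a uniformly colored family of at least $\alpha n$ edge-disjoint copies of $H$ in $G$ such that, on every edge and on every cycle of $H$, each position determines the smallest one.
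\end{lemma}
\begin{proof}
Fix an order on $V(G)$ witnessing $\ccol_k(G-F)\le m$. A maximal family of edge-disjoint copies of $H$ in $G-F$ has more than $\e n/(2p)$ members, since deleting its edges and $F$ leaves an $H$-free graph. Apply Lemma~\ref{lem:color}. Losing a further factor $k!$, we may assume that all members induce the same order on $V(H)$.

For each $x\in V(G)$ and $w\in V(H)$, choose $f_w(x)\in\CR_k[x]$ uniformly and independently, where $\CR_k$ is taken in $G-F$. Keep a member $h$ if $f_w(h(u))=h(w)$ whenever $w$ is the smallest position of an edge or cycle of $H$ containing $u$. For each such pair $(u,w)$ we have $h(w)\in\CR_k[h(u)]$. There are at most $k^2$ pairs and they concern distinct choices, so $h$ is kept with probability at least $m^{-k^2}$. Among the members kept, $u$ determines $w$ for every such pair.
\end{proof}

\subsection{Constructing copies of $H$ along a spanning tree}

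\begin{lemma}\label{lem:tree}
Every connected graph with a linear order on its vertices has a spanning tree $S$ such that, for each edge outside $S$, the smaller end of the edge is the smallest vertex of its fundamental cycle.
\end{lemma}
\begin{proof}
Give each edge the rank of its smaller end as a weight, and take $S$ of maximum weight. An edge outside $S$ has minimum weight on its fundamental cycle, since otherwise an exchange would improve $S$. The minimum weight on a cycle is the rank of its smallest vertex.
\end{proof}

\begin{theorem}\label{thm:upper}
For every $H$ there is a constant $C$ with the following property. Suppose that $G$ is $\e$-far from being $H$-free and that $\ccol_{|H|}(G-F)\le m$ for a set $F$ of at most $\e|G|/2$ edges. Then $\texttt{\upshape Tester}(H,N)$ rejects $G$ with probability at least $2/3$ whenever $N\ge C(m/\e)^C$. In particular, every cyclically sparse class is testable in the random neighbor model.
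\end{theorem}
\begin{proof}
We use the notation of Lemma~\ref{lem:rooted}. The graph $G$ has at most $(m-1)n+n/2\le mn$ edges. Take the family given by that lemma, and apply Lemma~\ref{lem:clean} with $\gamma=\alpha/(4m)$.

Let $K$ be a component of $H$ with an edge, and let $u_0$ be the larger end of one of its edges. Since $u_0$ determines the other end and the members are edge-disjoint, $u_0$ is private. So at least $\alpha n/2$ vertices have position $u_0$.

Root at $u_0$ the spanning tree $S$ of $K$ given by Lemma~\ref{lem:tree}. For each edge $uw$ of $K$ outside $S$, with $w<u$, attach to $u$ a new leaf standing for $w$. The resulting tree has at most $p$ edges, and we regard it as a subtree of $B_k$ with the same root. With probability at least $\alpha\gamma^p/2$, an exploration starts at position $u_0$ and every query along this subtree succeeds for the position that the child stands for.

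Suppose that this happens, and let $\psi\colon V(K)\to V(G)$ give the images of the nodes of $S$. Each $\psi(u)$ has position $u$, so $\psi$ is injective. The images of the edges of $S$ have been returned. Consider an edge $uw$ outside $S$ with $w<u$. Every position on the path from $w$ to $u$ in $S$ determines $w$. For a vertex $x$ at such a position, let $\pi(x)=h(w)$, where $h$ is any member containing $x$. Consecutive vertices on the image of the path lie on a common member, so
\[
\pi(\psi(u))=\pi(\psi(w))=\psi(w).
\]
The query for the leaf attached to $u$ returned $\pi(\psi(u))$. It has therefore revealed the edge $\psi(u)\psi(w)$. Thus the exploration has found a copy of $K$ that respects positions.

With $N\ge2\ln(3k)/(\alpha\gamma^p)$ explorations, this happens for all components with an edge with probability at least $2/3$. The copies found are disjoint, because they use different positions. Isolated vertices of $H$ can be added, as $G$ contains $H$ and so $n\ge k$.
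\end{proof}

\subsection{From bouquets to cyclic coloring numbers}

\begin{proposition}\label{prop:bouquet}
Every class of bounded degeneracy with the bouquet property is cyclically sparse.
\end{proposition}
\begin{proof}
Let the class be $D$-degenerate with $D\ge1$. Fix $k\ge3$ and $\e\le1$, and let $c\le1$ be a constant for the bouquet property that is valid for all lengths up to $k$. Put $\alpha=c\e/k^{k+2}$ and $\gamma=\alpha/(4D)$. Let $G$ be an $n$-vertex graph of the class.

For each vertex $x$, let $R(x)$ consist of $x$, of its smaller neighbors in a fixed degeneracy order, and of every vertex $w$ such that, for some $1\le t<k$, a simple random walk from $x$ is at $w$ after $t$ steps with probability at least $\gamma^k$. Then $|R(x)|\le M:=D+k\gamma^{-k}$. Call an edge or a cycle \emph{rooted} if one of its vertices belongs to $R(x)$ for all its vertices $x$. Every edge is rooted.

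Take a maximal family of edge-disjoint unrooted cycles of length at most $k$. Suppose that it has more than $\e n/k$ members. It then contains a bouquet forest of at least $c\e n/k^2$ cycles of a common length $\ell$. Choose a common vertex in each component, and write each cycle as a copy of $C_\ell$ with this vertex at position $0$. Apply Lemmas~\ref{lem:color} and~\ref{lem:clean}, and let $x$ be a vertex at position $i$ on a remaining member $Q$. With probability at least $\gamma^i$, a random walk from $x$ succeeds for $i-1,i-2,\dots,0$ in turn. Such a walk stays in the component of $Q$, so it ends at $Q(0)$. Hence $Q(0)\in R(x)$ for every $x$ on $Q$, and $Q$ is rooted. This is a contradiction.

So the set $F$ of edges of the maximal family has size at most $\e n$, and every cycle of length at most $k$ in $G-F$ is rooted. Form an auxiliary graph by joining each $x$ to the other vertices of $R(x)$. Any $s$ vertices span at most $Ms$ of its edges, so we can order $V(G)$ such that each vertex has at most $2M$ smaller auxiliary neighbors. Consider an edge or a cycle of length at most $k$ in $G-F$ that contains $x$. Let $w$ be a vertex witnessing that it is rooted, and let $z$ be its smallest vertex. Then $w\in R(x)$ and $w\in R(z)$, so $z$ is $w$ or a smaller auxiliary neighbor of $w$. Therefore $\ccol_k(G-F)\le M(2M+1)$.
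\end{proof}

\section{Non-testability of the other monotone classes}\label{sec:lower}

We begin with an example. Take a regular graph of large degree, and replace each edge by two parallel paths of length two. The resulting $4$-cycles are edge-disjoint, and only a small fraction of them fit in a bouquet forest. A tester that crosses one path is unlikely to come back by the parallel one, so it sees a forest.

A class without the bouquet property need not contain anything so regular. Its vertices of high degree may determine one another in complicated ways, and a tester may see many cycles. We first simplify these dependencies until the cycles seen by a tester fall into groups, each close to one vertex and joined to the others only by bridges. We then build a bridgeless graph $H$ that is abundant in the input but fits in no such group.

Unbounded degeneracy is dealt with separately.

\begin{lemma}\label{lem:degenerate}
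A monotone class of unbounded degeneracy is not testable in the general model.
\end{lemma}
\begin{proof}
For every $d\ge4$, the class has a graph with $n$ vertices and at least $dn$ edges, for some $n>d$. A random set of $\lceil2n/\sqrt d\rceil$ vertices spans at least $2n$ edges in expectation. Keep all vertices, but only the edges inside one such set that spans at least $2n$ edges. The result is $1$-far from being $K_2$-free. Under random names, $q$ queries meet a non-isolated vertex with probability $O(q/\sqrt d)$. Otherwise they are answered as in the edgeless graph, which is also in the class.
\end{proof}

Until the end of Section~\ref{sec:view}, $\Cc$ is a monotone $D$-degenerate class in which the bouquet property fails for cycles of length $k$.

\subsection{Reduction to tidy systems of cycles}

A \emph{system} is an infinite sequence of nonempty, uniformly colored families of edge-disjoint copies of $C_k$, each lying in a graph of $\Cc$. We write $\Qq$ for the general term, and asymptotic notation refers to the sequence. A \emph{refinement} is obtained by passing to a subsequence and to subfamilies of size $\Omega(|\Qq|)$. Let $V_i$ be the set of vertices at position $i$, and put
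\[
\mu(i,j)=\frac1{|\Qq|}\sum_{x\in V_i}\ \max_{y}\ \bigl|\{Q\in\Qq: Q(i)=x,\ Q(j)=y\}\bigr|.
\]
This is the largest fraction of $\Qq$ that forms a subfamily in which $i$ determines $j$.

A system is \emph{settled} if, for all positions $i,j$, either $\mu(i,j)=1$ in every term or $\mu(i,j)=o(1)$. In the first case we write $j\preceq i$ and say that $j$ is \emph{below} $i$. This is a preorder, and we call $i$ and $j$ \emph{equivalent} if each is below the other. A refinement of a settled system is settled, with the same preorder.

Every system has a settled refinement. Indeed, if a pair $(i,j)$ violates the definition, then $\mu(i,j)$ is bounded away from $0$ on a subsequence, and we can refine so that $i$ determines $j$ in every term. This can happen at most $k^2$ times.

In a settled system, a position that is not private is called a \emph{hub}. If $i$ is private, then $|V_i|=|\Qq|$. If $i$ is a hub, then $|V_i|=o(|\Qq|)$, because $i$ determines every position in a subfamily with one member through each vertex of $V_i$. Two hubs are never adjacent in $C_k$, since there are at least $|\Qq|$ and at most $D(|V_i|+|V_{i+1}|)$ edges between $V_i$ and $V_{i+1}$.

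\begin{definition}
A settled system is \emph{rootless} if no position is below all positions. It is \emph{tidy} if, in addition, any two minimal positions below a common hub are equivalent.
\end{definition}

A rootless system has two inequivalent minimal positions. They are hubs, and they have no common lower bound.

\begin{lemma}\label{lem:tidy}
There is a tidy system.
\end{lemma}
\begin{proof}
Take a sequence of families $\Qq$ of edge-disjoint $k$-cycles whose largest bouquet forests have size $o(|\Qq|)$. Apply Lemma~\ref{lem:color} and pass to a settled refinement. If some $j$ were below all positions, then any two intersecting members would agree at $j$, and the whole family would be a bouquet forest. So rootless systems exist.

Choose one with as many private positions as possible, and suppose that it is not tidy. Let $a$ and $b$ be inequivalent minimal positions below a hub $z$, with equivalence classes $A$ and $B$. Note that $z\notin A\cup B$. A \emph{fan} at $x\in V_a$ is a set of members through $x$, any two of which agree only on $A$. Fans at vertices of $V_b$ are defined likewise with $B$. Let $d$ be an integer tending to infinity so slowly that, eventually,
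\[
\eta:=d\sum_{j\notin A}\mu(a,j)+d\sum_{j\notin B}\mu(b,j)<1 .
\]

As long as some vertex $x\in V_a\cup V_b$ lies on a remaining member but has no fan of $d$ remaining members, delete all members through $x$. Say $x\in V_a$, and take a maximal fan at $x$. Each deleted member agrees with a member of this fan at some position $j\notin A$. So the number of members deleted at $x$ is at most $d$ times the sum, over $j\notin A$, of the contributions of $x$ to $|\Qq|\,\mu(a,j)$. Each vertex is treated at most once, so at most $\eta|\Qq|$ members are deleted, and some remain.

Let $n_a$ and $n_b$ count the vertices at positions $a$ and $b$ on the remaining members. By symmetry and passing to a subsequence, we may assume $n_a\ge n_b$. Choose a fan of size $d$ at each of the $n_a$ vertices. The unions of these fans, of size $dn_a$, form a new system. Let $\preceq'$ be the preorder of a settled refinement of it, and note that $\preceq'$ contains $\preceq$. The refined families have $\Omega(dn_a)$ members, so $a$ and $b$ are still hubs.

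Every position $y\notin A$ with $a\preceq' y$ is now private: two members that agree at $y$ lie in the same fan, and so are equal. Thus $z$ has become private. It also follows that $a\not\preceq'b$.

Finally, suppose that $j\preceq'a$ and $j\preceq'b$. As $a$ is a hub, two distinct members of one fan agree at $j$, so $j\in A$. But then $a\preceq'j\preceq'b$, which is false. Hence the new system is rootless and has more private positions, a contradiction.
\end{proof}

We fix a tidy system. An \emph{arc} is a subpath of a member between two cyclically consecutive hub positions. Its two ends have different positions. It has at least one inner vertex, and its inner vertices have private positions. An arc is \emph{crossing} if the positions of its ends have no common lower bound.

\subsection{Constructing the forbidden graph}

A \emph{labeled tree} is a finite rooted tree in which each edge is labeled by a hub or by the symbol $*$. By convention, no position is below $*$.

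For a labeled tree $T$, define a graph $U(T)$ as follows. For each node $t$, take a $k$-cycle with vertices $(t,j)$, $j\in\mathbb Z_k$, called the \emph{cycle of $t$}. Identify $(t,j)$ with $(t',j)$ whenever $j$ is below all the labels on the path from $t$ to $t'$. Vertices at private positions are never identified, so these cycles are edge-disjoint. They are also the bags of a tree decomposition, so $U(T)$ has treewidth less than $k$.

A \emph{$T$-sample} from $\Qq$ assigns a random member $Q_t$ to each node. The root receives a uniform member. Across an edge labeled $i$, the child receives a uniform member among those that agree with its parent at $i$. Across an edge labeled $*$, it receives a uniform member of $\Qq$. Whenever $(t,j)$ and $(t',j)$ are identified in $U(T)$, we have $Q_t(j)=Q_{t'}(j)$. The sample is \emph{generic} if there are no other coincidences. In that case the union of the $Q_t$ is isomorphic to $U(T)$.

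\begin{lemma}\label{lem:generic}
Let $T$ be a fixed labeled tree. In a $T$-sample from the system, or from any refinement of it, each $Q_t$ is uniform, and the sample is generic with probability $1-o(1)$.
\end{lemma}
\begin{proof}
Let $P_\lambda$ be the transition matrix for the label $\lambda$. It is symmetric and stochastic, so the members along any path of $T$ form a Markov chain with uniform marginals.

Consider functions from $\Qq$ to the Euclidean space with orthonormal basis $(\mathbf e_x)$ indexed by the vertices, with the inner product $\langle f,g\rangle=\mathbb E_Q\,[f(Q)\cdot g(Q)]$. On this space each $P_\lambda$ is a conditional expectation, hence an orthogonal projection. Fix a position $j$ and let $f(Q)=\mathbf e_{Q(j)}$, so that $\|f\|=1$. If $j\preceq i$, then $P_if=f$. If $j\not\preceq i$, then
\[
\|P_if\|^2=\sum_x\Pr[Q(i)=x]\sum_y\Pr[Q(j)=y\mid Q(i)=x]^2\le\mu(i,j)=o(1).
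\]
Such an $i$ exists because the system is rootless. Hence also $\|P_*f\|=\|P_*P_if\|=o(1)$.

If the path from $t$ to $t'$ has labels $\lambda_1,\dots,\lambda_\ell$, then
\[
\Pr[Q_t(j)=Q_{t'}(j)]=\langle f,P_{\lambda_1}\cdots P_{\lambda_\ell}f\rangle .
\]
Suppose that $j$ is not below all these labels, and let $\lambda_s$ be the last one that it is not below. The later projections fix $f$ and the earlier ones do not increase norms, so the probability is at most $\|P_{\lambda_s}f\|=o(1)$. A union bound over $t,t',j$ concludes.
\end{proof}

\begin{lemma}\label{lem:H}
There is a labeled tree $T_1$ such that $H=U(T_1)$ is connected and has the following property. For every labeled tree $T$ and every vertex $w$ of $U(T)$, the union of the cycles of nodes that contain $w$ is $H$-free.
\end{lemma}
\begin{proof}
By (S1), $\wcol_k(U(T))$ has a maximum $M$ over all labeled trees. Let $T_0$ attain it. Fix two hubs $a,b$ with no common lower bound. Replacing an edge labeled $*$ by a path with labels $a,b$ does not change the identifications among the old nodes. So we may assume that $T_0$ has no label $*$. Let $T_1$ consist of two copies of $T_0$ joined by a path with labels $a,b$. Then $H=U(T_1)$ is connected and contains two disjoint copies of $U(T_0)$.

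Let $J$ be the union of the cycles of nodes through a vertex $w$ of some $U(T)$, and suppose that $J$ contains $H$. Consider any order on $U(T)$, and let $y$ be the smallest vertex of $J$. Any two vertices of $J$ are at distance at most $k$ in $J$, so $y$ is weakly $k$-reachable from all of $J$. One of the two copies of $U(T_0)$ avoids $y$. Some vertex of this copy weakly $k$-reaches at least $M$ vertices of the copy, and it reaches $y$ as well. Hence $\wcol_k(U(T))>M$, a contradiction.
\end{proof}

We fix this $H$. Every vertex and every edge of $H$ lies on a cycle. The next lemma describes the graphs that a tester will see.

\begin{lemma}\label{lem:view}
Let $(Q_t)$ be a generic $T$-sample. For each node $t$, let $A_t$ be an arc of $Q_t$ such that every label other than $*$ on an edge at $t$ is the position of an end of $A_t$. Then $W=\bigcup_tA_t$ is $H$-free.
\end{lemma}
\begin{proof}
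We first show that the edges of a crossing arc $A_t$ are bridges of $W$. Let $a$ and $b$ be the positions of its ends. For $\lambda\in\{a,b,*\}$, let $X_\lambda$ be the set of vertices of the members $Q_{t'}$ for which the path from $t$ to $t'$ starts with the label $\lambda$. Add $Q_t(a)$ to $X_a$ and $Q_t(b)$ to $X_b$. By genericity, the position of a vertex in $X_a\cap X_b$ would be below both $a$ and $b$, so there is no such vertex. Also by genericity, $X_*$ avoids $X_a\cup X_b$, and the inner vertices of $A_t$ avoid all three sets. Every other arc $A_{t'}$ lies within one of the three sets, which proves the claim.

A copy of $H$ in $W$ therefore uses only edges of non-crossing arcs. Choose a representative in each equivalence class of minimal positions. By tidiness, each hub $i$ has exactly one representative $\rho(i)$ below it. If $A_t$ is non-crossing, with ends at positions $i$ and $i'$, then $\rho(i)=\rho(i')$. We call $Q_t(\rho(i))$ the \emph{anchor} of $A_t$.

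Two of the arcs can meet only in a common end. If this end has position $i$ and both arcs are non-crossing, then they have the same anchor, since $i$ determines $\rho(i)$. As $H$ is connected, all the arcs used by the copy have the same anchor $w$. So the copy lies in the union of the members $Q_t$ that contain $w$. This contradicts Lemma~\ref{lem:H}.
\end{proof}

\subsection{The hard inputs}\label{sec:view}

A tester that knows $\Cc$ might infer unseen edges from the degrees it observes. To prevent this, we keep most of $\Qq$ out of the input.

\begin{lemma}\label{lem:spare}
There are a refinement $\Pp\subseteq\Qq$ with $|\Pp|\ge|\Qq|/(64k)$ and numbers $L\to\infty$ such that $L\le d_\Pp(x)\le d_\Qq(x)/4$ for every vertex $x$ at a hub position on a member of $\Pp$.
\end{lemma}
\begin{proof}
There are $o(|\Qq|)$ vertices at hub positions. So all but $o(|\Qq|)$ members $Q$ have $d_\Qq(x)\ge8$ for each of their vertices $x$ at a hub position.

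Select each member independently with probability $1/(16k)$, and condition on such a $Q$ being selected. For each of these vertices $x$, Markov's inequality shows that more than $d_\Qq(x)/8$ other members through $x$ are selected with probability at most $1/(2k)$. So, with probability at least $1/2$, each of them lies on at most $d_\Qq(x)/4$ selected members. Retain the selected members for which this holds. For some outcome, at least $(1-o(1))|\Qq|/(32k)$ members are retained.

Now repeatedly delete the members through any vertex at a hub position that lies on fewer than $L$ of them. If $L$ grows slowly enough, only $o(|\Qq|)$ members are lost.
\end{proof}

Let $G^+$ be the union of the members of $\Qq$, and let $n=|G^+|$. Then $|\Qq|\le n\le k|\Qq|$ and $n\to\infty$. The input $G$ is the spanning subgraph of $G^+$ formed by the edges of $\Pp$. All subgraphs of $G^+$ belong to $\Cc$. Positions of vertices refer to $\Qq$, so isolated vertices of $G$ also have positions. Put $\e=1/(200k^2|T_1|)$.

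\begin{lemma}\label{lem:far}
Far enough along the sequence, $G$ is $\e$-far from being $H$-free.
\end{lemma}
\begin{proof}
Let $F$ be a set of edges meeting every copy of $H$ in $G$. By Lemma~\ref{lem:generic}, a $T_1$-sample from $\Pp$ is generic, and so uses an edge of $F$, with probability at least $1/2$. Each $Q_t$ is uniform and at most $|F|$ members meet $F$, so this probability is at most $|T_1||F|/|\Pp|$. Hence $|F|\ge n/(128k^2|T_1|)$.
\end{proof}

\begin{lemma}\label{lem:accept}
Let $q$ be fixed. Any one-sided tester for $H$-freeness on $\Cc$ that makes at most $q$ general queries accepts a uniformly random representation of $G$ with probability $1-o(1)$.
\end{lemma}
\begin{proof}
There are finitely many representations of $n$-vertex graphs. So, for almost every choice of its random bits, the tester accepts all representations of all $H$-free $n$-vertex graphs of $\Cc$. Fix such a choice. We may assume that $L\ge2qk$ and $n\ge4qk$.

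\smallskip\noindent\emph{Exposing the representation.}
We reveal the representation gradually. A vertex is \emph{seen} once its name has been revealed. To \emph{expose} an arc of $\Pp$ is to reveal the names of all its vertices and the indices of its edges in the adjacency lists. Before answering a query, we take the following steps.
\begin{enumerate}
\item For each new name in the query, we reveal its vertex, which is uniform among the unseen vertices. If this vertex has a hub position, we abort. Otherwise it is isolated, or it is an inner vertex of an arc, which we expose.
\item Suppose that the query asks for an unrevealed entry in the list of a seen vertex $x$ at a hub position. This entry is uniform among the unexposed edges at $x$. We expose the arc that contains it.
\end{enumerate}
Every edge has an end at a private position, so all edges of $G$ between seen vertices are exposed. The query can therefore be answered from what has been revealed. At most $2q$ arcs are exposed and at most $2qk$ vertices are seen. Only $o(n)$ vertices have hub positions, so we abort with probability $o(1)$. Let $W$ be the union of the exposed arcs.

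\smallskip\noindent\emph{The graph $W$ is $H$-free with probability $1-o(1)$.}
Suppose that some arc is exposed. We form a labeled tree $T$ with one node $t$ for each exposed arc $A_t$, numbered in order of exposure and rooted at the first. Let $Q_t\in\Pp$ be the member containing $A_t$. A later arc exposed in step~1 is joined to the root with the label $*$. An arc exposed in step~2 at $x$ is joined to the first arc ending at $x$, and the label is the position of $x$. The labels satisfy the condition of Lemma~\ref{lem:view}.

Condition on the run up to the exposure of some arc, or on nothing for the first arc, and fix a member $Q$. The probability that the next arc is exposed in step~1 and lies in $Q$ is at most
\[
2q\cdot\frac{k}{n-2qk}\le\frac{4qk}{|\Pp|}.
\]
The probability that it is exposed in step~2 at a given vertex $x$ and lies in $Q$ is zero if $x\notin Q$. Otherwise it is at most $2/(2d_\Pp(x)-2q)\le2/d_\Pp(x)$.

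Hence, for any numbered labeled tree $T$ and any tuple $(Q_t)$, the run produces them with probability at most $(4qk)^{2q}$ times the probability that a $T$-sample from $\Pp$ equals $(Q_t)$. The number of possible trees depends only on $q$ and $k$. By Lemma~\ref{lem:generic}, the tuple produced is generic with probability $1-o(1)$. In that case $W$ is $H$-free by Lemma~\ref{lem:view}.

\smallskip\noindent\emph{An $H$-free graph with the same answers.}
Suppose that we did not abort and that $W$ is $H$-free. Let $X$ be the set of seen vertices at hub positions. Each $x\in X$ has $2d_\Qq(x)\ge8d_\Pp(x)$ neighbors in $G^+$. All of them have private positions, and at least $4d_\Pp(x)$ are unseen. A vertex at a private position has degree two in $G^+$. So every $Y\subseteq X$ has at least $\sum_{x\in Y}2d_\Pp(x)=\sum_{x\in Y}\deg_G(x)$ unseen neighbors in $G^+$.

By Hall's theorem, we can give each $x\in X$ a set of $\deg_G(x)-\deg_W(x)$ unseen neighbors in $G^+$, with these sets pairwise disjoint. Let $G^*$ be the spanning subgraph of $G^+$ formed by $W$ and the corresponding edges. The added edges are pendant, so $G^*$ is $H$-free, and it belongs to $\Cc$. The seen vertices have the same degrees, and the same adjacencies among themselves, in $G^*$ as in $G$. Thus $G^*$ has a representation that extends everything revealed, and on it the tester receives the same answers. The tester accepts $G^*$, so it accepts $G$.
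\end{proof}

\subsection{The characterization}

\begin{theorem}\label{thm:main}
For a monotone class $\Cc$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\Cc$ is testable in the random neighbor model.
\item[(ii)] $\Cc$ is testable in the general model.
\item[(iii)] $\Cc$ has bounded degeneracy and the bouquet property.
\item[(iv)] $\Cc$ is cyclically sparse.
\end{enumerate}
\end{theorem}
\begin{proof}
Simulating queries gives (i)$\Rightarrow$(ii). Assume (ii). The degeneracy is bounded by Lemma~\ref{lem:degenerate}. If the bouquet property failed, Lemmas~\ref{lem:far} and~\ref{lem:accept} would give a fixed $H$ and a fixed $\e$ for which every constant-query one-sided tester accepts some $\e$-far input with probability greater than $1/3$. So (iii) holds. Proposition~\ref{prop:bouquet} gives (iii)$\Rightarrow$(iv), and Theorem~\ref{thm:upper} gives (iv)$\Rightarrow$(i).
\end{proof}

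\section{Bounded expansion and nowhere dense classes}\label{sec:sparsity}

\subsection{The case of bounded expansion}

For a class $\Cc$, replace each vertex of each graph by two non-adjacent twins, and each edge by the four corresponding edges. Let $\Cc^{(2)}$ be the class of all subgraphs of the resulting graphs.

\begin{corollary}\label{cor:twins}
A monotone class $\Cc$ has bounded expansion if and only if $\Cc^{(2)}$ is testable.
\end{corollary}
\begin{proof}
Placing twins next to each other in the order shows that duplication at most doubles $\wcol_k$. So if $\Cc$ has bounded expansion, then $\Cc^{(2)}$ is testable by (S1) and Theorem~\ref{thm:upper}.

Conversely, let $\Cc^{(2)}$ be testable. By Theorem~\ref{thm:main}, it is $D$-degenerate for some $D$ and has the bouquet property. Fix $r$, and let $c$ be a constant for that property valid for all lengths up to $2r+2$. Suppose that $\Cc$ contains a subdivision of $F$ with at most $r$ new vertices per edge. At most $D|F|$ edges of $F$ are not subdivided. Choose one twin of each branch vertex. Each subdivided edge gives a cycle through the chosen twins of its ends and through both twins of each inner vertex.

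These cycles are edge-disjoint, have at most $r$ different lengths, and meet only at branch vertices. A bouquet forest among them corresponds to a forest of stars in $F$, so it has fewer than $|F|$ members. Hence $|E(F)|\le(D+r/c)|F|$, and (S2) applies.
\end{proof}

\subsection{The case of nowhere dense classes}

The remaining lower bounds hold for two-sided error. They use a birthday argument of the kind found in \cite{ELR24}.

\begin{lemma}\label{lem:birthday}
Let $r\ge1$. Let $F_0$ and $F_1$ be loopless $\Delta$-regular multigraphs with the same number of vertices and with at most two edges between any two vertices. Distinguishing their $r$-subdivisions with success probability $2/3$ takes $\Omega(\sqrt\Delta)$ general queries.
\end{lemma}
\begin{proof}
Let $\nu\ge\Delta/2$ be the number of branch vertices. We may assume that $\Delta$ is large and that the number $q$ of queries is at most $\sqrt\Delta$. Expose a random representation as in Lemma~\ref{lem:accept}, one subdivided edge at a time. There are at most $2q$ steps, and at most $4q$ branch vertices are seen. Call a step \emph{bad} if a new name belongs to a branch vertex, or if the new path has a previously seen end other than the vertex whose list was queried.

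For a new name, at most $\nu+4qr\Delta$ of the at least $r\nu\Delta/4$ unseen vertices make the step bad. For a new list entry, at most $8q$ of the at least $\Delta-2q$ unexposed edges do. So each step is bad with probability $O(q/\Delta)$.

A step that is not bad shows a new path, either disjoint from everything seen or attached only at the queried vertex. Its names and list indices have the same conditional distribution for both graphs. The two runs can thus be coupled to agree except with probability $O(q^2/\Delta)$.
\end{proof}

\begin{theorem}\label{thm:nd}
Let $\Cc$ be a monotone class.
\begin{enumerate}
\item[(a)] If $\Cc$ is nowhere dense, then for all $H$, $\e$ and $\delta>0$, $H$-freeness can be tested on $\Cc$ with one-sided error and $O(n^\delta)$ random neighbor queries.
\item[(b)] Otherwise, there are a cycle $H$ and $\e>0$ such that testing $H$-freeness on $\Cc$ takes $\Omega(n^{1/4})$ queries for infinitely many $n$, even in the general model and with two-sided error.
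\end{enumerate}
\end{theorem}
\begin{proof}
For (a), apply Theorem~\ref{thm:upper} with $F=\emptyset$. By (S4), we can take $m=O(n^{\delta/C})$.

For (b), take $r$ as in (S3), and let $H=C_{3(r+1)}$. Let $F_0$ be $C_6$ with each vertex replaced by $t$ twins, and let $F_1$ consist of two disjoint copies of $K_{t,t,t}$. Both are $2t$-regular with $6t$ vertices, and their $r$-subdivisions have $n=6t+6rt^2$ vertices. The first subdivision is $H$-free. The edges of $F_1$ split into $2t^2$ triangles, so the second is $1/(4r+4)$-far from being $H$-free. Lemma~\ref{lem:birthday} gives the bound $\Omega(\sqrt t)=\Omega(n^{1/4})$.
\end{proof}

In particular, testable monotone classes are nowhere dense. We finish by separating the three notions. Let $\mathcal F$ be the class of graphs whose girth is at least their maximum degree. It contains $\Delta$-regular graphs for every $\Delta$ \cite{ES63}. Let $\Cc_1$ consist of the subgraphs of the $1$-subdivisions of graphs in $\mathcal F$. Define $\Cc_2$ in the same way, but replace each edge by two parallel paths of length two. Both classes are monotone and $2$-degenerate.

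\begin{proposition}
The class $\Cc_1$ is testable and does not have bounded expansion. The class $\Cc_2$ is nowhere dense, and $C_4$-freeness cannot be tested on it with a constant number of general queries, even with two-sided error.
\end{proposition}
\begin{proof}
By (S2), $\Cc_1$ does not have bounded expansion. If a graph of $\Cc_1$ has a cycle of length at most $k$, then its maximum degree is at most $k$, so its $\ccol_k$ is bounded in terms of $k$. Otherwise only edges matter, and $\ccol_k\le3$. So Theorem~\ref{thm:upper} applies.

Suppose that the graph of $\Cc_2$ built from $F\in\mathcal F$ contains the $r$-subdivision of $K_t$, with $t\ge4$. Its branch vertices are vertices of $F$, so $F$ has a cycle of length at most $3(r+1)$. The maximum degree of $F$ is then at most $3(r+1)$, and $t-1\le6(r+1)$. By (S3), $\Cc_2$ is nowhere dense.

Finally, let $F_0\in\mathcal F$ be $\Delta$-regular with $\Delta$ divisible by $4$. By Petersen's $2$-factor theorem, it has a $(\Delta/2)$-regular spanning subgraph. Double each edge of this subgraph to get $F_1$. The $1$-subdivisions of $F_0$ and $F_1$ both belong to $\Cc_2$. The first is $C_4$-free. The second has $n=|F_0|(1+\Delta/2)$ vertices and $|F_0|\Delta/4\ge n/3$ edge-disjoint $4$-cycles, so it is $1/4$-far from being $C_4$-free. Lemma~\ref{lem:birthday} applies with arbitrarily large $\Delta$.
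\end{proof}

\section{Outlook}

Does Theorem~\ref{thm:main} also hold for two-sided error? The proof of Lemma~\ref{lem:accept} builds an $H$-free graph after the run of the tester. A two-sided lower bound needs a distribution on $H$-free graphs chosen in advance, and we obtain one only in the settings of Lemma~\ref{lem:degenerate} and Section~\ref{sec:sparsity}.

Another direction is to drop monotonicity. Cyclic sparsity remains sufficient, but it is no longer necessary, as the class of complete graphs shows. Hereditary classes of bounded degeneracy are the natural next case. There, a chord that cannot be deleted may lead a tester around a cycle that it would otherwise miss.

\end{document}
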